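\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\F{\mathbb F}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{definition}{\smallskip\noindent{\bf Definition\/}:}{\smallskip\par}
\newenvironment{remark}{\smallskip\noindent{\bf Remark\/}.}{\smallskip\par}
\newenvironment{proof}{\noindent{\bf Proof\/}.}{{ $\Box$}\smallskip\par}

\title{Poincar\'e series of plane branches and the converse of the Borodzik--Livingston theorem.\footnote{Math. Subject Class. 14H20, 14H50, 57K18}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\sloppy
\maketitle

\begin{abstract}
If a plane branch is the only singularity of a rational plane curve of degree $d$, its Poincar\'e series satisfies an identity known as the semigroup distribution property. We prove that, for branches with three or more Puiseux pairs, this identity implies the existence of the curve, with exactly two one-parameter families of exceptions. Together with the known results for one and two pairs, this gives a numerical criterion for the existence of a rational unicuspidal curve with any prescribed cusp.
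\end{abstract}

\section*{Introduction}

Let $(C,0)\subset(\C^2,0)$ be an irreducible curve germ. Orders of functions on $C$ define a filtration $\{J(s)\}$ of the ring ${\cal O}_{\C^2,0}$, with Poincar\'e series $P(t)=\sum_{s\in S}t^s$, where $S$ is the semigroup of the branch. Campillo, Delgado and Gusein-Zade \cite{CDG} expressed series of this kind, and their motivic versions, through the Hilbert function of the filtration and through an embedded resolution. Here we compare these two descriptions in order to answer a global question: when is the branch the only singularity of a rational curve of degree $d$ in $\P^2$?

A necessary condition on $P(t)$, the distribution property, was conjectured in \cite{FLMN1} and proved by Borodzik and Livingston \cite{BL}. On the question of its sufficiency see \cite{FLMN3}, \cite{Bod}, \cite{DS}. The realizable branches with one Puiseux pair were found in \cite{FLMN2}, and those with two pairs in \cite{Liu}, \cite{Bod}. The latter works contain two branches, for $d=17$ and $d=20$, which have the property and are not realizable. Degrees up to $30$ were treated in \cite{DS}.

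We settle the question for three or more pairs in all degrees (Theorem~\ref{main}). The two branches just mentioned start two infinite families, and these contain all the exceptions.

The distribution property consists of two opposite inequalities. One of them yields an embedding of a definite lattice into $\Z^n$. This is the lattice used for torus knots by Owens and Strle \cite{OwS} (see also \cite{AGLL}); the same lattice serves for every cable. The other inequality yields a ruled surface. It is a numerical counterpart of the pencil which Daigle and Melle-Hern\'andez \cite{DM} attach to an existing curve. The required curve is constructed from a fibre of this surface.

\section{The distribution property.}\label{sec1}

Let $\beta_0<\ldots<\beta_g$ be the minimal generators of $S$, so that $g$ is the number of Puiseux pairs. Let $\delta$ be the number of gaps of $S$, and let $R(s)=\#(S\cap[0,s])=\dim{\cal O}_{\C^2,0}/J(s+1)$.

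\begin{definition}
The pair $(S,d)$ has the {\it distribution property} if $2\delta=(d-1)(d-2)$ and $R(jd)=\binom{j+2}{2}$ for $0\le j<d$. Equivalently,
$$
\sum_{s\in S}t^{\lceil s/d\rceil}=\frac{1-t^d}{(1-t)^2}\,.
$$
The pair is {\it realizable} if there is a rational curve of degree $d$ in $\P^2$ whose only singular point is a branch with semigroup $S$.
\end{definition}

\begin{theorem}\label{main}
Let $g\ge3$. The pair $(S,d)$ is realizable if and only if it has the distribution property and belongs to neither of the families
\begin{eqnarray*}
{\rm (I)}&d=16\alpha+1,&S=\langle 8\alpha,\ 28\alpha,\ 64\alpha+4,\ 64\alpha^2+8\alpha+1\rangle,\\
{\rm (II)}&d=18\alpha+2,&S=\langle 12\alpha,\ 18\alpha,\ 54\alpha+6,\ 54\alpha^2+12\alpha+1\rangle,
\end{eqnarray*}
where $\alpha\ge2$. All pairs in these families have the distribution property.
\end{theorem}

The necessity of the distribution property is the theorem of \cite{BL}. Up to the end of Section~\ref{sec5} we assume that $g\ge3$ and that the property holds.

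Put $p=\gcd(\beta_0,\ldots,\beta_{g-1})$, $q=\beta_g$ and
$$
k=pq-d^2 .
$$
The numbers $b_i=\beta_i/p$, $i<g$, generate the semigroup $S'$ of a plane branch, with $\delta'$ gaps. The knot ${\cal K}$ of $S$ is the $(p,q)$-cable of the knot ${\cal K}'$ of $S'$. Since $2\delta=(p-1)(q-1)+2p\delta'$, one has
\begin{equation}\label{adj}
3d+k-1=q+p\,(1-2\delta').
\end{equation}
Let $q/p=[a_0;a_1,\ldots,a_r]$ with $m:=a_r\ge2$. As $g\ge3$, one has $a_0\ge26$. Let $q_*/p_*=[a_0;a_1,\ldots,a_{r-1}]$, and put $p_0=p-kp_*$, $q_0=q-kq_*$, $u=m-k$. Note also that
\begin{equation}\label{nine}
\beta_1<9\beta_0 .
\end{equation}
Indeed, otherwise $R(3d)=10$ gives $3\beta_0\le d$, which contradicts $R(d)=3$.

We recall the shape of the minimal embedded resolution (see \cite{Cas}). The {\it weight} of a curve is minus its self-intersection number. A {\it run} $2^a$ is a chain of $a$ curves of weight $2$. A {\it node} is a branching vertex of the graph, and a {\it twig} is a branch at a node which is a chain. Read from the last exceptional curve $E$, its two sides are
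\begin{equation}\label{sides}
(2^{m-1},\Theta_{r-1},2^{a_{r-2}-1},\Theta_{r-3},\ldots)\quad\mbox{and}\quad(\Theta_r,2^{a_{r-1}-1},\Theta_{r-2},\ldots).
\end{equation}
The curve $\Theta_r$ has weight $m+1$, and the other $\Theta_i$ have weights $a_i+2$. The side with even indices is a twig ending with $2^{a_1-1}$. The other side reaches $\Theta_1$, which either is the preceding node $\nu$ or is joined to $\nu$ by a run.

\section{The definite lattice of the last Puiseux pair.}\label{sec2}

In this section $k\ge2$. Let $\Lambda$ be the lattice of the star-shaped graph with central vertex of square $2$ and legs
$$
(2^{k-1}),\quad(2^{m-1},v_{r-1},2^{a_{r-2}-1},v_{r-3},\ldots),\quad(v_r,2^{a_{r-1}-1},v_{r-2},\ldots).
$$
The last two legs end at $v_0$ and $v_1$, in some order. Adjacent vertices have product $-1$. One has $v_0^2=a_0+1$. For $i\ge1$ one has $v_i^2=a_i+2$, diminished by $1$ if $i=1$ and by $1$ if $i=r$. Put $z=v_0$ and $w=v_r$.

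The two legs have determinants $q$ and $p$. The reciprocals of their continued fractions add up to $1+1/pq$, and to $1$ after deleting $z$. So $\Lambda$ is positive definite of determinant $d^2$. Let $n$ be its rank. We write $|\cdot|_1$ for the sum of the absolute values of the coordinates.

\begin{proposition}\label{emb}
The lattice $\Lambda$ embeds into $\Z^n$. Choose the basis so that the coordinates of $z$ are nonnegative, and put $\omega=(z^2-2\delta'-|z|_1)/2$. Then for all $t\in\Z^n$
\begin{equation}\label{count}
\#\bigl(S'\cap[0,\,t\cdot z-\omega)\bigr)\le\sum_i t_i(t_i+1)/2 .
\end{equation}
\end{proposition}

\begin{proof}
In the surgery diagram of the graph, tie the knot ${\cal K}'$ into the component $z$. The resulting $4$-manifold $W$ has intersection form $\Lambda$ and boundary $Y=S^3_{d^2}({\cal K})$. To see this, replace the leg $(2^{k-1})$ by a $(-k)$-framed meridian of the central circle, whose framing becomes $1$. The remaining chain blows down to $z$ with a $0$-framed meridian, and these cancel. The meridian of the central circle is a regular Seifert fibre, so it becomes the $(p,q)$-cable with framing $pq-k$.

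We use two facts on the Heegaard Floer correction terms ${\rm d}$.
\begin{itemize}
\item For a positive definite cobordism with $b_1=0$ between rational homology spheres, from $Y_1$ to $Y$, one has ${\rm d}(Y)\le{\rm d}(Y_1)+(c_1^2-b_2)/4$. The two sides are congruent modulo $2$ \cite{OzS}.
\item For an algebraic knot, ${\rm d}(S^3_N({\cal K}),i_0)$ is the minimum over $i\equiv i_0\bmod N$ of
$$
\frac{(N-2i)^2-N}{4N}-2\,\#\bigl(S\cap[0,\delta-i)\bigr).
$$
The minimum is attained for $|i|\le N/2$ (\cite{NW}, \cite{BL}).
\end{itemize}
So the distribution property says that ${\rm d}(Y,i)=0$ for $i\equiv\delta-1\bmod d$.

The subgroup of order $d$ in $\Lambda^*/\Lambda=\Z/d^2$ defines a unimodular lattice $L\supset\Lambda$. Its characteristic vectors $c$ restrict on $Y$ to a conjugation invariant class modulo $d$. As $c^2\equiv n\bmod 8$, the corresponding correction terms are even integers. Hence this is the class of $\delta-1$. It follows that $c^2\ge n$ for all $c$, and $L\cong\Z^n$ by the theorem of Elkies \cite{El}.

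Now apply the inequality to the part of $W$ between $S^3_{z^2}({\cal K}')$ and $Y$, with $c=(2t_i+1)_i$. This gives (\ref{count}).
\end{proof}

For $t=0$ we get $\omega\ge0$. By (\ref{adj}), this means
\begin{equation}\label{l1}
|z|_1\le\bigl(3d+k-1-(q-a_0p)\bigr)/p .
\end{equation}

The runs $2^{m-1}$, $2^{k-1}$ and the centre form a chain. In suitable coordinates it is $f_1-f_2,\ldots,f_{m+k-1}-f_{m+k}$, with centre $f_m-f_{m+1}$. (The other embedding of a chain of length $3$ is excluded, since $v_{r-1}$ has products $-1$ and $0$ with its ends.) Put $G=f_1+\ldots+f_{m+k}$. For $j<r$ one has
$$
v_j=\alpha_jG+v_j'\quad(j<r-1),\qquad v_{r-1}=-f_1+\alpha_{r-1}G+v_{r-1}',
$$
where a prime denotes the component orthogonal to $f_1,\ldots,f_{m+k}$. The vertices of the remaining runs are orthogonal to these coordinates.

\begin{lemma}\label{lw}
One has $w=f_{m+1}+\ldots+f_{m+k}+w'$ and $u\ge0$. If $r=1$, then $u\ge1$.
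\end{lemma}

\begin{proof}
Since $w^2\le m+1$, the only other possibility is $w=-(f_1+\ldots+f_m)+w'$. Suppose it holds. We show by descending induction that $\alpha_j=0$ for $j\ge1$.

The vertices preceding $v_j$, the run $2^{a_j-1}$ and the unit vector $f_m$ (in place of the centre) form a linear chain. Blow it down, that is, repeatedly add a unit vector to its neighbours and remove it. This follows the Euclidean algorithm. Its last stage gives $a_j$ orthonormal vectors, orthogonal to all of $f_1,\ldots,f_{m+k}$. Each of them is a combination of the chain in which $f_m$ has coefficient $N\ge m$ and the neighbour of $v_j$ has coefficient $1$. So its product with $v_j$ is $N\alpha_j-1\ne0$. If $\alpha_j\ne0$, then $v_j^2\ge a_j+m+k-1>a_j+2$, which is false.

At the end of the process $v_1$ becomes the zero vector. Pairing with $z$ gives $N\alpha_0=1$ with $N\ge2$, a contradiction. So $w$ has the stated form.

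Thus $w'^2=u+1$ for $r\ge2$ and $w'^2=u$ for $r=1$. If $r\ge2$, then $w'\neq0$: otherwise the product of $w$ with its second neighbour would be divisible by $k$. If $r=1$ and $u=0$, then $d^2=a_0p^2$, and (\ref{adj}) modulo $p$ gives $p=2$. With $d=2c$, (\ref{adj}) then says that $c^2-3c$ is odd, which is impossible.
\end{proof}

For $r\ge2$ one has $q-a_0p\ge m\ge k$. Hence (\ref{l1}) gives
\begin{equation}\label{l1b}
|z|_1<3d/p<3\sqrt{q/p}\qquad(r\ge2).
\end{equation}

\begin{remark}
Let $u=0$ and $a=a_{r-1}$. Then $w'$ and its partial sums with the following run are $a$ orthonormal vectors. Their products with $v_j$ are all $-\alpha_jk$, except that the last one is $-\alpha_jk-1$ if $j=r-2$. In particular $\alpha_{r-1}=0$.
\end{remark}

\begin{lemma}\label{arith}
Suppose that $\alpha_j=0$ for $1\le j<r$. Then $p_*=x^2$ and $p_0=y^2$ with positive integers $x,y$, and $\alpha_0\ne0$. Let $\eta$ be the sign of $\alpha_0$.

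If $r$ is odd, then $\theta=\alpha_0p/y$ is an integer, $z'^2\ge(\alpha_0kx/y)^2$, and
$$
q_*=\theta^2-2\alpha_0,\qquad xd=\eta(\theta p-y),\qquad p\mid x^2+y^2+1+3\eta xy .
$$

If $r$ is even, then $\theta=\alpha_0p/x$ is an integer, $y^2z'^2\ge(\alpha_0kx)^2-2|\alpha_0|k+1$, $\gcd(y,p)=1$, and
$$
q_0=\theta^2+2\alpha_0k,\qquad yd=\eta(\theta p+kx),\qquad p\mid x^2+y^2-1+3\eta xy .
$$
\end{lemma}

\begin{proof}
Let $\Lambda_1$ and $\Lambda_2$ be the chains which start at $v_{r-1}'$ and $w'$ and continue along the legs, with $z$ omitted. They are orthogonal, and their determinants are the coprime numbers $p_*$ and $p_0$. Together they have full rank in $\Z^{n-m-k}$. So both determinants are squares.

The first diagonal entries of the inverse Gram matrices are $p/p_*-m$ and $p_*/p_0$. The corner entries are $1/p_*$ and $1/p_0$. The vector $z'$ has products $\alpha_0$ and $-\alpha_0k$ with the first vertices, and an additional $-1$ with the last vertex on its leg. Computing its projections gives the bounds for $z'^2$. Since
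$$
m+k+(p/p_*-m)+k^2p_*/p_0=p^2/(p_*p_0),
$$
the same computation gives the stated value of $q_*$ ($r$ odd) or $q_0$ ($r$ even). This number is the determinant of the respective chain prolonged by a vertex of square $z^2$. For $r=1$ the chain $\Lambda_1$ is empty, and the term $-2\alpha_0$ comes from $-f_1$. The rational number $\theta$ has an integer square, so it is an integer.

The formulae for $d$ follow from the identities
\begin{equation}\label{ident}
p_*d^2=q_*p^2+p_0\quad(r\mbox{ odd}),\qquad p_0d^2=q_0p^2+k^2p_*\quad(r\mbox{ even}).
\end{equation}
For even $r$, a prime dividing $y$ and $p$ divides $k$ and $\theta$, hence also $q_0$. But $p_0$ and $q_0$ are coprime. Finally, multiply (\ref{adj}) by $x^2$ and reduce modulo $p$, using $x^2q\equiv(-1)^{r-1}$ and $kx^2\equiv-y^2$. This gives the divisibilities.
\end{proof}

\section{The ruled surface.}\label{sec3}

Now $k$ is arbitrary. Take the infinitely near points of the minimal embedded resolution. If $k\le0$, add the next $-k$ points of the branch. If $k\ge1$, omit the last $k$ points. Let $m_i$ be the multiplicities. In the Picard lattice of the corresponding blow-up of $\P^2$, with standard basis $H,{\bf e}_i$ and canonical class $K$, put
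$$
F=dH-\sum m_i{\bf e}_i .
$$
Then $F^2=0$ and $K\cdot F=-2$. The {\it degree} of a class is its product with $H$.

If $k\le0$, only the last exceptional curve $E_0$ meets $F$, and $E_0\cdot F=1$. If $k\ge1$, then $E$ and $k-1$ curves of the run $2^{m-1}$ have been contracted. By Lemma~\ref{lw} (trivially for $k=1$) there is a next curve $E_0$ on that side. With $E_*=\Theta_r$ one has
$$
E_0\cdot F=E_0\cdot E_*=1,\qquad E_*\cdot F=k .
$$
Put $e=-E_0^2$. Then $e=1$, except that $e=a_{r-1}+1$ if $u=0$. Let $V$ be the union of the other exceptional curves. Their weights are at least $2$.

\begin{proposition}\label{ruled}
The lattice is the Picard lattice of a blow-up $X$ of the Hirzebruch surface $\F_e$ with the following properties. The class $F$ is the fibre, $E_0$ is the negative section, and the components of $V$ are components of fibres. All other components of singular fibres are $(-1)$-curves. For $k\ge1$ they have nonnegative products with the class $E_*$.
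\end{proposition}

\begin{proof}
Put $\chi(D)=1+D\cdot(D-K)/2$. We claim that
\begin{equation}\label{nef}
\chi(D)\ge1,\ \deg D\ge0\quad\Longrightarrow\quad D\cdot F\ge0 .
\end{equation}
Let $D=jH-\sum t_i{\bf e}_i$ violate this. Subtracting $F$, or replacing a negative $t_i$ by $0$, neither decreases $\chi$ nor increases $D\cdot F$. So we may assume that $0\le j<d$ and $t_i\ge0$. The germs with virtual multiplicities $t_i$ form a subspace of codimension at most $\sum t_i(t_i+1)/2<\binom{j+2}2$. Their orders on the branch are at least $\sum t_im_i>jd$. This contradicts $R(jd)=\binom{j+2}2$.

By (\ref{nef}), $F$ is nonnegative on all images of $H$ and ${\bf e}_i$ under the Cremona (Weyl) group. So Noether's inequality reduces $F$ to $H-{\bf e}_1$. Hence $F^\perp$ is generated by pairs of exceptional classes $\varepsilon_i$, $F-\varepsilon_i$, where different pairs are orthogonal. They have positive degrees, since all $m_i>0$.

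If such a class $\varepsilon$ had negative product with $B=E_0$ or $B=E_*$, then $\varepsilon-B$ would violate (\ref{nef}). So these products are nonnegative, and we may choose the $\varepsilon_i$ orthogonal to $E_0$.

Write a component of $V$ as $B=aF-\sum x_i\tilde\varepsilon_i$, with $x_i\ge0$ and $\tilde\varepsilon_i\in\{\varepsilon_i,F-\varepsilon_i\}$. Adjunction gives $a=1-\sum x_i(x_i-1)/2$, and $\deg B=0$ gives $a>0$. Thus $a=1$ and $x_i\le1$. According to whether $B\cdot E_0$ is $1$ or $0$,
$$
B=F-\sum_{j\in I(B)}\varepsilon_j\qquad\mbox{or}\qquad B=\varepsilon_{i(B)}-\sum_{j\in I(B)}\varepsilon_j .
$$
Since $B\cdot B'\ge0$ for $B\ne B'$, the indices $i(B)$ are distinct. Moreover, $I(B)$ and $I(B')$ have a common element only if $i(B')\in I(B)$ or $i(B)\in I(B')$. The relation ``$i(B)$ precedes $I(B)$'' has no cycles: by the degrees, the classes along a cycle would add up to zero. So a common element is unique, and no index lies in three sets $I(B)$.

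These are the proximity rules for a sequence of blow-ups of $\F_e$. Assign distinct fibres to the classes of the first kind. Take as the $j$th centre the intersection of the two curves $B$ with $j\in I(B)$, a general point of the only such curve, or a general point of a new fibre.
\end{proof}

We call the component of a fibre which meets $E_0$ its {\it base}. Let $k\ge1$. The Picard number of $X$ is $3+\#V$. So exactly one singular fibre has two components outside $V$, and the others have one. If there is only one, it is the unique $(-1)$-curve of the fibre and has multiplicity at least $2$. The base then belongs to $V$.

The class $E_*$ need not be effective on $X$. For each component $B$ of a singular fibre take $E_*\cdot B$ general curvettes of $B$. Call their images in $\F_e$ the {\it prescribed germs}. The image of $E_*$ is $kE_0+(ke+1)F$. By adjunction the $\delta$-invariants of the prescribed germs add up to $k(k-1)e/2$.

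\begin{lemma}\label{real}
The pair $(S,d)$ is realizable if $k\le1$. For $k\ge2$ it is realizable provided there is an irreducible curve $\Gamma\in|kE_0+(ke+1)F|$ on $\F_e$ such that:

(a) its germs along suitable fibres, taken together with these fibres, are equisingular to the prescribed ones;

(b) one more fibre meets $\Gamma$ only at the point $\Gamma\cap E_0$.
\end{lemma}

\begin{proof}
For $k\le0$ the divisor $V+E_0$ has the graph of the resolution, so it contracts to a smooth point. The result is $\P^2$, and a general fibre becomes the required curve.

For $k\ge1$ use (a) to place the centres so that the strict transform of $\Gamma$ has class $E_*$. It is then a smooth rational curve. Contract $V+E_0+E_*$ and take the image of the fibre from (b). For $k=1$ any smooth member of the linear system serves as $\Gamma$.
\end{proof}

Let $V_*$ be the union of the connected components of $V$ which meet $E_*$. It is connected unless $E_*=\nu$, which requires $r=1$.

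\begin{lemma}\label{lA}
Let $r$ be odd, and let $V_*$ lie in a fibre whose base is not in $V$. Let $A$ be the other component of this fibre outside $V$, and let $d_A$ be its degree.

(a) One has $d_A=p/\sqrt{p_0}$ and $A\cdot E_*<d_Ad/(pq_*)$.

\noindent Suppose moreover that $V_*$ is connected and $A\cdot E_*=0$.

(b) If $d_A\ge3$ and $\beta_1<5\beta_0$, then the prescribed germ coming from $V_*$ is transversal to the fibre and has first Puiseux exponent $\beta_1/\beta_0$.

(c) Let $r=1$ and $(p,k)=(4,3)$ or $(6,2)$. Then $d_Ad/p=\alpha d_A^2+1$ with an integer $\alpha$, and $S'=\langle\alpha S_A,\ \alpha d_A^2+1\rangle$. Here $S_A=\langle3,4\rangle$ or $\langle2,7\rangle$ in the first case, and $S_A=\langle2,3\rangle$ in the second.
\end{lemma}

\begin{proof}
The base is a $(-1)$-curve. So $V_*+A$ is the exceptional divisor over one point, and $A$ is its only $(-1)$-curve. For an exceptional curve $B$ let $Z_B=\sum m_i(B){\bf e}_i$, where $m_i(B)$ are the multiplicities of a curvette of $B$. Put $Z_*=Z_{E_*}$. Then $Z_*^2=-p_*q_*$ and $F\cdot Z_*=pq_*$, and $V_*$ has determinant $q_*$.

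(a) The projection of $A$ orthogonal to $V_*$ is $d_AH-\lambda Z_*$ with $\lambda>A\cdot E_*$. It is orthogonal to $F$, so $\lambda=d_Ad/(pq_*)$. Its square is $-1/q_*$, because $V_*+A$ is unimodular. Now use (\ref{ident}).

(b) Here $A=d_AH-Z_B$, and the multiplicities $c_i=m_i(B)$ satisfy
\begin{equation}\label{ci}
\sum c_i^2=d_A^2+1,\qquad\sum c_i=3d_A-1 .
\end{equation}
Suppose $B$ is the first node or lies on one of its two twigs. Then its curvette is monomial, of type $(b,a)$ with $1\le a/b\le5$. Also $ab=d_A^2+1$ and $a+b=3d_A$. So $8<(a+b)^2/ab\le36/5$, which is absurd.

Therefore the first node keeps both its twigs in the resolution graph $V_*+A$. It is the first node of that graph as well, and $E_*$ meets $V_*$ beyond it. Only one centre lies on the base, which gives the transversality.

(c) Put $l=d_A$, so $l=4$ or $3$. By (\ref{ci}), the sequence $(c_i)$ is $(3,1^8)$, $(2^3,1^5)$ or $(2,1^6)$, and its last point is free. Define the rational number $\alpha$ by $ld/p=\alpha l^2+1$. The multiplicities $\mu_i=m_i(E_*)$ are those of $S'$, followed by ones. By (\ref{adj}), (\ref{ident}) and $A\cdot F=0$,
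$$
\sum\mu_i=3\alpha l,\qquad\sum\mu_i^2=\alpha^2l^2+2\alpha,\qquad\sum\mu_ic_i=\alpha l^2+1 .
$$
Before the last point of $(c_i)$ one has $\mu_i=\epsilon c_i$ with an integer $\epsilon$. At that point $\mu_i=t:=\xi l^2+1$, where $\xi=\alpha-\epsilon$. Summing from that point on, we get
$$
\sum\mu_i(t-\mu_i)=\xi(3lt-t-1).
$$
If $\xi>0$, this is less than $t(t-1)$.

On the other hand, whenever a multiplicity sequence drops from $a$ to $b$, the Euclidean algorithm shows that the remaining terms add up to at least $a+b-1$. So the left-hand side is at least $\sum(a-b)(a+b-1)=t(t-1)$. Hence $\xi=0$ and $t=1$, which is the assertion.
\end{proof}

\section{The last Puiseux pair for $k\ge3$.}\label{sec4}

\begin{proposition}\label{last}
Let $k\ge3$. Then $\alpha_j=0$ for $1\le j<r$, and $\alpha:=-\alpha_0>0$. Either $r=1$, $p=k+1$, $x=1$, or $r=3$, $(a_1,a_2,a_3)=(1,3,k)$, $p=4k+1$, $x=2$. In both cases
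$$
p_0=1,\qquad xd=\alpha p^2+1,\qquad q_*=\alpha^2p^2+2\alpha .
$$
\end{proposition}

We first use the ruled surface to bound the partial quotients.

\begin{lemma}\label{bound}
Consider the indices $1\le i<r$, omitting $r-1$ if $u=0$. At most one of them has $v_i^2>2k+2$, except that for $k=3$ and $a_1=1$ one may have $v_2^2=9$ in addition.
\end{lemma}

\begin{proof}
We may assume that $r\ge3$. Then $V=T\sqcup U$, where the chain $T$ is what remains of the twig in (\ref{sides}), and $U$ is connected and contains all the nodes. If $T$ is empty, then $r=3$, $u=0$, $a_1=1$, and there is nothing to prove.

The {\it near ends} of $T$ and $U$ are their components meeting $E_0+E_*$. Let $Q\subset U$ be the chain from the near end up to, but excluding, $\nu$. Each $a_i$ in question occurs both in $T$ and in $Q\cup\nu$, as a weight $a_i+2$ or as a run $2^{a_i-1}$.

Successively contract all $(-1)$-curves in fibres which have zero product with $E_0+E_*$. Call the remaining components {\it survivors}. All centres of the remaining blow-ups of $\F_e$ lie on the prescribed germs. We use four facts.
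\begin{itemize}
\item[(i)] A survivor has multiplicity at most $k$ in its fibre. After the contraction its weight is at most $k+1$, by the proximity inequality.
\item[(ii)] Along an unbranched chain of curves of $V$ starting at an end of a fibre, the multiplicities strictly increase. If the next curve has multiplicity at most $k$, the chain has length less than $k$ and weights at most $k$.
\item[(iii)] A branch of a fibre at a component, which contains neither the base nor a $(-1)$-curve, is a chain attached at its end and contains an earlier exceptional curve.
\item[(iv)] If no fibre component outside $V$ meets $Q$, and $\nu$ has multiplicity at most $k$, then the lemma holds by (ii). Only $a_1$ can be large.
\end{itemize}

Suppose that $U$ meets only one fibre component $N$ outside $V$. As $g\ge3$, (iii) shows that $U$ contains the base and that $N$ is attached beyond $\nu$. Two branches at $\nu$ contain curves created before $\nu$, so the branch containing $N$ contracts to a point of $\nu$. The class $E_*$ meets this branch, and (iv) applies.

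So let $U$ meet two such components. Then $T$ meets exactly one, say $N$. If the curve of $T$ meeting $N$ survives, apply (ii) on both sides of it. All runs in $T$ have length less than $2k$, and at most one weight exceeds $k$, so we are done.

Otherwise $N$ is contracted and joins $T$ to $U$. The second component $M$ meets the rest of the fibre only at $U$. Let $\Sigma$ be the connected component of the contracted locus containing $N$. It separates the near ends, so it contracts to the intersection point of two survivors $B_1\subset T$ and $B_2\subset U$. Any side branch of the path from $B_1$ to $B_2$ contains a $(-1)$-curve. So $T\cap\Sigma$ is a terminal piece of $T$, with $N$ at its far end.

If $N$ meets $B_2$, then $T\cap\Sigma$ is a run and the weight of $B_1$ changes by one. By (i) and (ii), only $a_1$ can be large. Assume from now on that $U\cap\Sigma\ne\emptyset$.

Note that $M$ and $\nu$ cannot be contracted so as to leave a chain joining the near ends. The ends of such a fibre have multiplicity one, which would give $k=1$. In particular, if $M\subset\Sigma$, then $\nu$ survives and (iv) applies.

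Let $M\not\subset\Sigma$. Then $\Sigma$ is a chain, and $U\cap\Sigma$ is a terminal piece of a twig $J$ at a node $\nu'$. By (iv) we may assume that $M$ meets $Q$ or that $\nu$ is contracted together with $M$. A connected contracted set meets at most two survivors. So the preceding note shows that $\nu'$ survives.

The branch at $\nu'$ which neither is $J$ nor leads to the near end does not meet $M$. By (iii), $\nu'$ is the first node and this branch is its other twig. By (ii) and (\ref{nine}), the weights in $J$ are at most $k+2$. Its runs have length less than $k$, except that the run at its free end may have length up to $7$.

Finally, $\Sigma$ arises by successively blowing up intersection points. A curve blown up $\ell$ times produces on the other side of $N$ a run of length $\ell-2$, or of length $\ell-1$ if the curve meets $N$. All runs in $\Sigma$ arise in this way. Hence:
\begin{itemize}
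\item the weights in $T\cap\Sigma$ are at most $k+2$, except that the far end, if it is $\Theta_2$, may have weight up to $9$;
\item the weight of $B_1$ is at most $2k+2$;
\item the runs in $T\cap\Sigma$ have length at most $k$, except the one produced by $B_2$.
\end{itemize}
The part of $T$ before $B_1$ is covered by (ii).
\end{proof}

\begin{lemma}\label{users}
For $k\ge3$ one has $\alpha_j=0$ for $1\le j<r$.
\end{lemma}

\begin{proof}
Let $\alpha_j\ne0$, and put $v=v_j$, $a=a_j$.

{\it Step 1: $a$ is large.} Let $u\ge1$. One has $v'\cdot w'=-\alpha_jk$, or $-\alpha_jk-1$ if $v$ is adjacent to $w$. In particular $v^2\ge m+k$. Project $v'$ to $w'$ and, in the first and third cases below, to the chain containing the run $2^{a-1}$:
$$
\begin{array}{ll}
v^2\ge 2k+u-1+k^2/(u+1/a)\ge4k-1-1/a&\mbox{if }j=r-1,\\[2pt]
v^2\ge 2k+u+k^2/(u+1)\ge4k-1&\mbox{if }j<r-1,\ v\cdot w=0,\\[2pt]
v^2\ge 2k+u+\frac{(k-1)^2}{u+1}+\frac a{a+1}\ge4k-3+\frac a{a+1}&\mbox{if }v\cdot w=-1 .
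\end{array}
$$
In the third case $a_{r-1}=1$, $\alpha_{r-1}=0$ and $v'\cdot v_{r-1}'=\alpha_j$. Thus $v^2\ge4k-2$. For $u=0$ the Remark in Section~\ref{sec2}, with the same extra term if $v\cdot w=-1$, gives $j\ne r-1$ and $v^2\ge2k+5a_{r-1}$.

So $j$ is the exceptional index of Lemma~\ref{bound}, and $\alpha_i=0$ for the other $i\ge1$. If $j\ge2$, the outer neighbour of $v$ has square at most $9$ for $k=3$. It adds at least $1/9$ to the bounds above, and the vertex $v_{j-1}$ makes the third one strict. Hence $a\ge9$ in all cases. Also $a>2k+2$ and $a>w'^2+1$, and $a>v_{r-1}^2$ if $u=0$.

{\it Step 2: the run $2^{a-1}$ has coordinates of its own.} Write it as $h_1-h_2,\ldots,h_{a-1}-h_a$, between $v_{j+1}$ and $v_{j-1}$. We claim that on these coordinates $v_{j+1}$ is $-h_1$, $v_{j-1}$ is $h_a$ (if $j\ge2$), and all other vertices except $z$ vanish.

For $v$ this holds because $\alpha_j\ne0$. A vertex not adjacent to the run is constant on the $h_i$. If the constant is nonzero, its square is at least $a$. It must then be $v_2=\pm\sum h_i$ with $v_2^2=9$ and $j\ge4$.

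If $v_{j+1}$ is not as claimed, it has at least $a-1$ nonzero coordinates among the $h_i$. One more coordinate is needed for the product with its inner neighbour. This contradicts the bounds of Step~1 and Lemma~\ref{bound}. So $v_{j+1}$ is as claimed, and then $v_2=\pm\sum h_i$ is impossible, as it is not orthogonal to $v_{j+1}$.

If $v_{j-1}$ is not as claimed, it needs one more coordinate $f$ to be orthogonal to $v_{j+1}$. This forces $k=3$, $j=3$, $a=9$ and $v_2^2=9$. The outer neighbour of $v_3$ now has square $2$, so Step~1 allows $v_3^2=11$ only if $v_3\cdot w=-1$. Then $v_4'=-h_1\pm f$. From $v_3\cdot v_2=0$ we get $v_3\cdot f=0$, which contradicts $v_3'\cdot v_4'=\alpha_3$. The claim follows.

{\it Step 3: $|z|_1$ is too large.} Delete $z$ and the run, and drop the coordinates $h_i$. We get $n-a$ vectors in $\Z^{n-a}$. They form a star and, for $j\ge2$, a separate chain.

Truncated before $v$, the long leg of the star is complementary to the leg ending at $v_{j+1}+h_1$. Their common determinant is at least $m\ge k$. So the Schur complement of the centre is at least $1/k-1/(ak^2)>0$. The vectors therefore form a rational basis. The dual vector of the end of one of these two legs has square less than $1+27/(26k)<1.35$. The dual vector of an end of the chain has square at most $1$.

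Let $j\ge2$. Then $z=\gamma\sum h_i+z''$, and the nonzero products of $z''$ with the basis come from $\gamma$, $-\gamma$ and $-1$ at ends. So the length $\rho$ of $z''$ is at most $1.54|\gamma|+1.17$. Since $z^2>26$, either $|\gamma|\ge2$, or $|\gamma|=1$ and $a\ge11$. In both cases $\rho\le a|\gamma|/4$. With $a\ge9$ this gives
$$
|z|_1\ge a|\gamma|+\rho\ge3\sqrt{a\gamma^2+\rho^2}>3\sqrt{q/p}\,,
$$
contrary to (\ref{l1b}).

For $j=1$ one has $z=\gamma\sum h_i+h_a+z''$ with $\gamma\neq0$ and $\rho\le1.17|\gamma|$. The same inequalities hold with $\gamma+1/a$ in place of $\gamma$, because $q/p<z^2-1+1/a$.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{last}.}
Lemma~\ref{arith} applies, and $p=kx^2+y^2$. Write $x^2+y^2\pm1+3\eta xy=lp$. Since $k\ge3$, comparing sizes gives $l=0$ if $\eta=-1$, and $l=1$ if $\eta=1$.

If $l=1$, then $(k-1)x^2=3xy\pm1$, so $x=1$. For odd $r$ we get $k=3y+2$ and $3d+k-1-q=p(3\theta-\theta^2+2\alpha_0)$. For even $r$ we get $k=3y$, hence $y=1$, and $3d+k-1-q=p(3\theta-\theta^2+2-6\alpha_0)$. Both are even multiples of $p$, contrary to (\ref{adj}).

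So $\alpha=-\alpha_0>0$ and $x^2+y^2\pm1=3xy$. Put $\tau=y/x$. Apart from $(x,y)=(1,1)$, $(2,1)$, $(1,2)$ with $r$ odd, one has $\tau\ge5/2$ or $\tau\le2/5$.

For $(1,2)$ one has $r=1$ and $u=4$. Then (\ref{l1}) gives $\alpha(2k+4)+1+\alpha k/2\le3\alpha(k+4)/2+1$, so $k\le2$.

In the other two ranges $r\ge2$, and (\ref{l1b}) gives
\begin{equation}\label{tau}
\alpha(2k+u)+|z'|_1<3\alpha(k/\tau+\tau)+\kappa,
\end{equation}
where $\kappa=1$ for odd $r$ and $\kappa=0$ for even $r$.

If $\tau\ge5/2$, use $u\ge\tau^2-1$ and $|z'|_1\ge\alpha k/\tau-1$. Then (\ref{tau}) gives $2k(1-1/\tau)+\tau^2-1-3\tau<2$. But the left-hand side is at least $2.35$.

If $\tau\le2/5$, then $u=0$ and $0\le\tau^{-2}-a_{r-1}\le1$. The Remark in Section~\ref{sec2} and the bound for $z'^2$ give $|z'|_1\ge\alpha k\tau^{-2}$, less $2/y^2$ if $r$ is even. So $k(2+\tau^{-2}-3/\tau)-3\tau$ is less than $1$ for odd $r$, and less than $2/y^2$ for even $r$. But it is at least $1.05$, and for $y=1$, where $x=3$, it is at least $5$.

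The two remaining solutions give the stated continued fractions.
{ $\Box$}\smallskip

\section{Construction of the curves.}\label{sec5}

We prove that $(S,d)$ is realizable or belongs to (I) or (II). By Lemma~\ref{real} we may assume that $k\ge2$. Let $(\xi,\zeta)$ be the standard affine coordinates on $\F_e$, with fibres $\xi={\rm const}$.

\medskip\noindent{\it The case $k\ge3$.}
By Proposition~\ref{last}, $E_0$ is the end of the twig, so $V=V_*$ and there is only one singular fibre. Also $e=x^2$ and $d<q_*$. Lemma~\ref{lA}(a) gives $d_A=p$ and $A\cdot E_*=0$.

It suffices to show that the prescribed germ is a branch of type $(k,ke+1)$ transversal to the fibre. Then $\Gamma=\{\zeta^k=\xi^{ke+1}\}$ satisfies Lemma~\ref{real}. When $V$ is connected, let $\mu\le k$ be the multiplicity of the germ coming from $V$. Its $\delta$-invariant is $k(k-1)e/2$, since any other prescribed germs are smooth and pass through other points.

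\smallskip\noindent{\it Let $p=4k+1$.}
Then $V$ is connected. Let $0=s_0<s_1<\ldots$ be the elements of $S'$. From $R(2d)=6$ we get $s_5\le\alpha p$. Up to sign, $z$ has $2k$ coordinates $\alpha$ and four coordinates $\alpha k$, so $\omega\le3\alpha/4$. Take $t_i=1$ on those four coordinates in (\ref{count}). This gives $s_4\ge\alpha(4k-3/4)$. Hence
$$
s_5/s_4<1+1/(2k).
$$
In particular $b_1<5b_0$, and Lemma~\ref{lA}(b) applies. The numbers $s_4$ and $s_5$ lie in $\langle b_0,b_1\rangle$. After multiplication by $\mu/b_0$ they become integers. The first of them is at most $4k$, so they differ by $1$. Thus $\mu$ and $\beta=\mu b_1/b_0\le4k+1$ are coprime. Now $(\mu-1)(\beta-1)=4k(k-1)$ forces $(\mu,\beta)=(k,4k+1)$.

\smallskip\noindent{\it Let $p=k+1$.}
Up to sign, the coordinates of $z$ are $\alpha+1$, $\alpha$ ($2k$ times) and $\alpha k$. So $\omega=\alpha$. The distribution property gives
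\begin{equation}\label{grid}
\#(S'\cap[0,\alpha pl])=\binom{l+2}2\qquad(0\le l<p).
\end{equation}
Compare this with (\ref{count}), taking $t_i=l$ on the last coordinate and $0$ on the others. We see that $S'$ has no elements strictly between $\alpha p(l-1)$ and $\alpha((p-1)l-1)$, for $1\le l\le p-2$.

In particular $b_0\ge\alpha(p-2)$. Unless $p=4$ and $b_0=2\alpha$, we have $2b_0>\alpha p$. Then induction on $l$ gives $lb_0\ge\alpha((p-1)l-1)$ for $l\le p-2$, so
\begin{equation}\label{b0}
b_0\ge\alpha\,\frac{p^2-3p+1}{p-2}\,,\qquad b_1\le\alpha p .
\end{equation}

We show that $V$ is connected. Otherwise $E_*=\nu$. Then $p'q'=a_0=\alpha(d+1)$, where $q'=b_{g-1}$ and $p'=\gcd(b_0,\ldots,b_{g-2})$. The curve $A$ meets the twig at $\nu$. The intersection numbers of the curvettes of this twig with the branch are multiples of $pq'$. So $A\cdot F=0$ gives $q'\le d$, and $p'>\alpha$.

As $p'$ divides $b_0$ and $b_1$, the case $p=4$, $b_0=2\alpha$ is excluded. By (\ref{b0}), $(b_0,b_1)=p'\cdot(p-2,p-1)$ and $b_2=q'>\alpha p(p-1)$. The $\binom{p+1}2$-th element of $\langle p-2,p-1\rangle$ is $p^2-2p+2$. So (\ref{grid}) gives $p'(p^2-2p+2)\le\alpha p(p-1)$. With (\ref{b0}) this gives $p^2-4p+2\le0$, which is false for $p\ge4$.

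So $V$ is connected. If $p=4$ and $b_0=2\alpha$, Lemma~\ref{lA}(c) gives the family (I). Otherwise (\ref{b0}) gives $b_1/b_0<(k+1)/(k-1)$, and Lemma~\ref{lA}(b) applies. The second multiplicity of the germ is less than $2\mu/(k-1)\le3$. It could equal $2$ only for $\mu=k$, and then the $\delta$-invariant would be too large. So the type is $(\mu,\mu+1)$, and $\mu=k$.

\medskip\noindent{\it The case $k=2$.}
First we exclude two continued fractions with $u=0$.

If $r=2$, then $\alpha_1=0$ by the Remark in Section~\ref{sec2}. Lemma~\ref{arith} gives $y=1$ and $2x^2+1\mid x+3\eta$. So $x=3$ and $\eta=-1$. Then $|z|_1\ge22|\alpha_0|-1$, whereas (\ref{l1b}) gives $|z|_1<19|\alpha_0|$.

Let $r=3$ and $a_1=4$. Then $\alpha_2=0$. Also $\alpha_1=0$, since otherwise the estimate of Step~1 above gives $v_1^2>5$. Now $y=2$, $x\ge3$ and $2x^2+4\mid x^2+5+6\eta x$. So $x=5$ and $\eta=-1$. Then $|z|_1\ge17|\alpha_0|$, whereas (\ref{l1b}) gives $|z|_1<16.3|\alpha_0|$.

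Along the $i$th singular fibre the prescribed germs have the type of $\zeta^2=\xi^{n_i}$, where $\sum\lfloor n_i/2\rfloor=e$. Call the fibre {\it ramified} if $n_i$ is odd, that is, if $E_*$ meets a component of multiplicity $2$. If at most one fibre is ramified, take
$$
\Gamma=\Bigl\{\zeta^2=\prod(\xi-\xi_i)^{n_i}\Bigr\},
$$
with one more simple factor if all $n_i$ are even. The right-hand side has degree $2e+1$, and Lemma~\ref{real} applies.

Suppose that two fibres are ramified. Since $(r,u)\ne(2,0)$, the curve $E_0$ is not a node. So one fibre contains the only component $V_0$ of $V$ meeting $E_0$, and a single $(-1)$-curve $N$. The other fibre contains a component of $V_*$.

The first fibre contains no component of $V_*$. Otherwise $E_*=\nu$ and $V_0$ is a run. Then $N$ must meet its far end, the fibre is the chain $(2,\ldots,2,1,u)$, and $E_*$ meets its end of multiplicity one.

So $N$ has multiplicity $2$, and all weights in $V_0$ equal $2$. The twigs at the first node contain a curve of larger weight. Therefore $V_0$ is the remainder of the last twig, $V_0=2^3$, and $r$ is odd. Having excluded $r=3$, $a_1=4$, we get $r=1$ and $p=6$. The second fibre is ramified, so $V_*$ is connected and $A\cdot E_*=0$. Lemma~\ref{lA}(c) gives the family (II).

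\section{The exceptional families.}\label{sec6}

It remains to prove the assertions of Theorem~\ref{main} about (I) and (II). For $p\ge3$, Tono's curves of type I \cite{To} have degree $d=\alpha p^2+1$ and semigroup
$$
S_p=\langle\alpha p(p-1),\ \alpha p^2,\ pd,\ \alpha p(d+1)+1\rangle .
$$
These pairs have the distribution property by \cite{BL}.

\begin{proposition}
The pairs (I) and (II) have the distribution property and are not realizable.
\end{proposition}

\begin{proof}
The semigroup (I) is the disjoint union of the sets $bq+4di+4\alpha\langle2,7\rangle$, where $0\le b\le3$ and $0\le i<\alpha$. For $S_4$ the same holds with $\langle3,4\rangle$, which differs from $\langle2,7\rangle$ by having $3$ instead of $2$. One has $q\equiv4\alpha+1\bmod d$. None of the four intervals $b(4\alpha+1)+[8\alpha,12\alpha)$ contains a multiple of $d=16\alpha+1$. So the numbers $R(jd)$ are the same for both semigroups.

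For (II), equation (\ref{adj}) holds, so by the symmetry of $S$ it suffices to consider $j<d_1:=9\alpha+1$. The semigroups (II) and $S_3$ have the same $S'=\langle2\alpha,3\alpha,d_1\rangle$. Let $q_1$ be the last generator of $S_3$, so that $q=2q_1-1$. Then
$$
R(jd)=\sum_{b=0}^2\#\Bigl(S'\cap\Bigl[0,\ \frac{jd_1-bq_1}3+\frac b6\Bigr]\Bigr).
$$
Without the terms $b/6$ this is the corresponding number for $S_3$. These terms can only add an element $(jd_1-2q_1+1)/3=id_1+\alpha$ with $i<\alpha$. No such number belongs to $S'$.

Now suppose that a curve $C$ exists. Blow up only its multiple points. The last exceptional curve is $E_*$, and the others form the connected divisor $V_*$. The strict transform of $C$ is a smooth rational curve which meets $E_*$ at a single point. Its square is $1$ in case (I). In case (II) its square is $4$ and its class is divisible by $2$.

So its linear system gives a birational morphism onto $\P^2$, under which $C$ becomes a line or a smooth conic respectively. This morphism contracts $V_*$ and one more curve $A$. The arguments of Lemma~\ref{lA}(a),(b) apply to it. They show that $A\cdot E_*=0$ and that the image $\Gamma$ of $E_*$ has a single singular point, a branch with first exponent $\beta_1/\beta_0$. Also, $C$ meets $\Gamma$ only at one smooth point.

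In case (I), $\Gamma$ is a quartic with a cusp of type $(2,7)$. By \cite{LZ}, an irreducible simply connected curve in $\C^2$ is equivalent to a quasihomogeneous one. So the coordinate ring of $\Gamma\setminus C$ is $\C[t^2,t^7]$, which has no element of degree $3$. But projection from the point $\Gamma\cap C$ gives such an element.

In case (II), $\Gamma$ is a cuspidal cubic. The group of its smooth points has no torsion, so $\Gamma\cap C$ is the flex. The only conic with sixfold contact there is the double tangent line, a contradiction.
\end{proof}

\end{document}
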